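# Zero-dimensional spectrum and positive Lyapunov exponent for a dense set of almost periodic potentials

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f$ be a minimal translation of an infinite compact metrizable group $X$. For real-valued $v\in C(X)$, consider
$$(Hu)_n=u_{n+1}+u_{n-1}+v(f^nx)u_n .$$
Write $\Sigma(v)$ for the spectrum and $L_v(E,\lambda)$ for the Lyapunov exponent of $\lambda v$ at energy $E$.

**Known results.**

* If $X$ is a Cantor group, Avila [A] found a dense set of $v$ such that, for all $\lambda\ne0$, $\Sigma(\lambda v)$ has measure zero and $L_v(\cdot,\lambda)$ is continuous and positive. Hausdorff dimension zero can also be achieved ([A, Remark 1.1], [DG]). For limit periodic spectra of lower box dimension zero, see [DFG].
* For general $X$, Avila, Bochi and Damanik [ABD] proved that $\Sigma(v)$ is generically a Cantor set.
* On the circle [DL], and for almost every translation of $\mathbb T^2$ [CDFG], continuous functions are uniform limits of *discontinuous* functions with zero-measure spectrum.

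Avila and Damanik [AD3, §1] record as open whether a generic continuous quasi-periodic potential has zero-measure spectrum. The introduction of [CDFG] notes that no continuous multi-frequency example was known.

**Theorem.** *Let $f$ be a minimal translation of any infinite compact metrizable group $X$, and let $\Gamma\subset\mathbb R\setminus\{0\}$ be countable. For a dense set of $v\in C(X)$:*

1. *for every $\lambda\neq0$, the function $L_v(\cdot,\lambda)$ is continuous and strictly positive on $\mathbb R$;*
2. *$\Sigma(\lambda v)$ has Hausdorff dimension zero for all $\lambda$ in a dense $G_\delta$ set containing $\Gamma$.*

**Corollary.** *For generic $v\in C(X)$, the spectrum has Hausdorff dimension zero, hence Lebesgue measure zero.*

The new case is that of groups which are not totally disconnected. It includes every minimal translation of every torus, with no arithmetic condition, and settles both questions above. For Cantor groups, Avila's theorem gives (2) for all $\lambda\neq0$. I do not claim this for the other groups.

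**Idea of the proof.** We first produce a thin spectrum with a function that has jumps. Interpolating across a jump drags eigenvalues through the gaps, and this is the main difficulty. However, the matrix
$$\begin{pmatrix} e&\sqrt{(e-a)(b-e)}\\ \sqrt{(e-a)(b-e)}&a+b-e\end{pmatrix}$$
has eigenvalues $a,b$ for every $e\in[a,b]$. So a moving eigenvalue can be frozen by coupling it to an auxiliary bound state at the right distance. Section 3 builds enough auxiliary states, and Section 5 uses them to remove the jumps one coordinate at a time.

Section 4 adapts earlier ideas: averaging over energy shifts [A], the use of Kotani's theorem through step functions [AD1], and iterated smoothing of the density of states [AD2].

**Tools.** We use the Thouless formula, the Combes–Thomas estimate, the basic properties of Weyl solutions in gaps (see [DF]), and the following results.

* (Johnson, see [DF].) At each energy in the spectrum of a minimal family, some member has a bounded nonzero solution.
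* (Kotani [K].) An ergodic, non-periodic potential taking finitely many values has positive Lyapunov exponent at almost every energy.
* ([ABD].) For $(X,f)$ as above, $\Sigma(v)$ is nowhere dense for generic $v\in C(X)$.
* ([ASS].) A trace class difference of two orthogonal projections has integer trace.

## 2. Notation and locality

For bounded $V:\mathbb Z\to\mathbb R$, let $H_V$ be the Schrödinger operator and $\sigma(V)$ its spectrum. For a compact interval $J$, possibly a point, let $\#(V,J)$ be the rank of $1_J(H_V)$. Spaces of sequences carry the product topology, and norms of potentials are sup norms.

The closed $r$-neighbourhood of $A\subset\mathbb R$ is $A^r$. Fix $\nu\in(0,1]$ and put
$$\mathfrak h(A)=\mathfrak h_\nu(A)=\inf\Big\{\sum|I_j|^\nu: A\subset\bigcup I_j,\ I_j\text{ open intervals}\Big\}.$$

Suppose a vector-valued function, defined on a dense subset of a compact metric space, has oscillation less than $\eta$ at every point of that space. A partition of unity then gives a continuous function within $\eta$ of it. We call this *mollification*.

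**Lemma 1.** *For each $r>0$ there is $\ell=\ell(r)$ with the following property. Suppose $\mathbb Z$ is partitioned into sets $B_j$, and $|V-V_j|\le r/2$ on the $\ell$-neighbourhood of $B_j$. Then for every compact interval $J$,*
$$\#(V,J)\le\sum_j\#(V_j,J^r).$$
*In particular, $\sigma(V)$ lies within distance $r$ of $\bigcup_j\sigma(V_j)$.*

We call the $V_j$ *local models* of $V$.

*Proof.* Let $\varphi$ be the $\ell^2$-normalized tent function of radius $\ell$, and let $\chi_j=(\sum_{k\in B_j}\varphi(\cdot-k)^2)^{1/2}$. Then $\sum_j\chi_j^2=1$ and $\sum_j|\chi_j(n+1)-\chi_j(n)|^2\le C\ell^{-2}$.

Write $J=[E-a,E+a]$. If the inequality fails, there is a unit vector $u\in\operatorname{Ran}1_J(H_V)$ with $1_{J^r}(H_{V_j})\chi_ju=0$ for all $j$. Commuting $\chi_j$ with $H_V$ gives
$$a+r\le\Big(\sum_j\|(H_{V_j}-E)\chi_ju\|^2\Big)^{1/2}\le a+r/2+C'/\ell .$$
This is false for large $\ell$. ∎

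## 3. Freezing the eigenvalues of defects

In this section, $\Omega$ is an infinite compact set of uniformly bounded sequences on which the shift $T$ acts minimally and uniquely ergodically. Let $\Sigma_0$ be its spectrum and $L$ its Lyapunov exponent. A *gap* is a component of $\mathbb R\setminus\Sigma_0$. On each gap, $L$ is positive and analytic, with $L''<0$. Fix an open set $O\supset\Sigma_0$ and $\epsilon>0$.

### 3.1. Defect families

A *defect family* is a compact metrizable space $\mathcal P$ together with triples $(V_p,\omega_p,t_p)\in\mathbb R^{\mathbb Z}\times\Omega\times\mathbb R$, $p\in\mathcal P$. Each triple is given up to simultaneous integer translation. We require:

* $(V_p,t_p)$ depends continuously on $p$, modulo translation;
* $V_p-\omega_p$ is supported in $[t_p-D,t_p+D]$ for a fixed $D$;
* $\sup_p\|V_p-\omega_p\|<\epsilon$.

The reference $\omega_p$ need not be continuous in $p$. All constructions below commute with translation. A *dressing* of the family is a defect family $(V'_p,\omega_p,t_p)$ with the same $\mathcal P,\omega_p,t_p$ and possibly larger $D$.

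Outside $\Sigma_0$, the spectrum of $V_p$ consists of isolated simple eigenvalues. By Lemma 1, they depend continuously on $p$. Hence $\sigma(\mathcal P)=\bigcup_p\sigma(V_p)$ is compact. Also, in a compact subset of a gap, distinct eigenvalues of $V_p$ are separated uniformly in $p$.

Given a gap, let $\phi$ be a continuous nondecreasing function which rises from $0$ to $1$ on a compact subinterval of it. Then
$$\Theta_\phi(p)=\sum_{e\in\sigma(V_p),\ 0<\phi(e)<1}\phi(e)\pmod 1$$
is a continuous map $\mathcal P\to\mathbb R/\mathbb Z$. By linear interpolation, its homotopy class is independent of $\phi$ and unchanged by dressing. The family is *balanced* if this class is trivial for every gap not contained in $O$.

**Proposition 2.** *For every $\eta>0$, a balanced family has a dressing with spectrum in $O\cup\mathcal E$, where $\mathcal E$ is open and $\mathfrak h(\mathcal E)<\eta$.*

The proof occupies the rest of this section.

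### 3.2. Tokens

Let $I$ be a bounded open interval, and let $K\supset\Sigma_0$ be a compact set disjoint from $\bar I$. A *token on $I$ with side set $K$* is a translation-equivariant family of sequences
$$\Phi(\omega,t,e)=\Phi_0(\omega,t)+s(\omega,t,e)\chi_t,\qquad (\omega,t,e)\in\Omega\times\mathbb R\times\bar I,$$
with the following properties.

* $\Phi_0$ and the scalar $s$ are continuous, and $s$ is strictly increasing in $e$.
* $\chi_t=\chi(\cdot-t)$, where $\chi:\mathbb R\to[0,1]$ is continuous, compactly supported, and equal to $1$ on $[-1,1]$.
* $\Phi_0(\omega,t)$ is supported within a bounded distance of $t$. It depends only on $t$ and on the entries of $\omega$ within a bounded distance of $t$.
* $\sup\|\Phi\|<\epsilon$ and $\sigma(\omega+\Phi(\omega,t,e))\setminus K=\{e\}$.

We call $t$ the position of the token and $e$ its energy.

A *chain* is a finite sequence of intervals $I_1,\dots,I_m$, none contained in $O$, such that each $I_k$ carries a token with side set in $O\cup I_1\cup\dots\cup I_{k-1}$. Let $\mathcal A$ be the union of $O$ and all intervals occurring in chains. Chains can be concatenated, so each compact subset of $\mathcal A$ is covered by $O$ and a single chain.

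**Lemma 3.** *If $\omega_0\in\Omega$ and $P$ is finitely supported with $\|P\|<\epsilon$, then $\sigma(\omega_0+P)\subset\mathcal A$.*

*Proof.* Suppose this fails for some $P^*$ in the cube $(-\epsilon,\epsilon)^{\{-M,\dots,M\}}$, where $M\ge2$.

*Step 1: a segment along which exactly one eigenvalue leaves $\mathcal A$.*

Fix $E\notin\Sigma_0$, and eliminate the two outer half-lines using Weyl solutions. The condition $E\in\sigma(\omega_0+P)$ becomes $D_E(P)=0$, where $D_E$ is a tridiagonal determinant. Its off-diagonal entries are $1$. Its diagonal entries are $z_n=P(n)+\omega_0(n)-E$, with constants added at the ends. An end site $\pm M$ is omitted if the corresponding Weyl solution vanishes there.

The polynomial $D_E$ is affine in each variable, and it is irreducible. Indeed, a factorization would split the variables into two disjoint sets, and so would separate some $z_n$ from $z_{n+1}$. But the coefficient of the product of all the other variables is $z_nz_{n+1}-1$, which does not factor.

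As a polynomial in $P$, $D_E$ has top coefficient $1$, and the coefficient of the product of all its variables except $P(0)$ is $\omega_0(0)-E$. So $D_E$ and $D_{E'}$ are not proportional when $E\ne E'$. Their common zero set therefore has codimension at least two, and almost every line through $0$ misses it.

Take $E^*\in\sigma(\omega_0+P^*)\setminus\mathcal A$. The nonzero polynomial $D_{E^*}$ is harmonic, so it changes sign near $P^*$. Since $D_{E^*}(0)\neq0$, there is an open set of $P$ in the cube for which $D_{E^*}$ vanishes somewhere on the segment $[0,P]$.

Consider the first point of such a segment at which the spectrum is not contained in $\mathcal A$. There, every eigenvalue outside $\mathcal A$ is an endpoint of a component of $\mathcal A$. There are only countably many endpoints, so for almost every such segment there is only one such eigenvalue.

After rescaling $P$, we obtain
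$$\sigma(\omega_0+uP)\subset\mathcal A\quad(0\le u<1),\qquad \sigma(\omega_0+P)\setminus\mathcal A=\{E_0\}.$$
The eigenvalue branch approaches $E_0$ from one side as $u\to1$. We assume it does so from below, the other case being symmetric. Put $Q=\bigcup_{0\le u\le1}\sigma(\omega_0+uP)$. There is $c>0$ with
$$Q\cap(E_0,E_0+2c]=\emptyset,\qquad [E_0-2c,E_0)\subset\mathcal A,\qquad \operatorname{dist}(E_0,\Sigma_0)>2c .$$

*Step 2: a token near $E_0$.*

Choose $0<r<c/10$ with $Q^{3r}\setminus[E_0,E_0+c]\subset\mathcal A$ and $\|P\|+2r<\epsilon$. Let $\ell=\ell(r)$.

Let $\varphi:\Omega\to[0,1]$ be continuous, depend on finitely many entries, and equal $1$ near $\omega_0$. Take its support so small that return times to it exceed $2M+6\ell$, and that its elements are within $r/2$ of $\omega_0$ on $[-M-2\ell,M+2\ell]$.

Let $\zeta:\mathbb R\to[0,1]$ be continuous, compactly supported, and equal to $1$ on a long interval about $0$. Put
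$$\Phi_0(\omega,t)=\sum_n\varphi(T^n\omega)\,\zeta(n-t)\,P(\cdot-n).$$
By minimality, if the interval is long enough, at least one coefficient always equals $1$. Choose $\chi$ equal to $1$ on the $(M+2\ell)$-neighbourhood of $\operatorname{supp}\zeta$.

For $|s|\le2r$, let $V=\omega+\Phi_0+s\chi_t$. Its local models are translates of $\omega_0+uP+s$, together with $\omega+s\chi_t$. Hence
$$\sigma(V)\subset(Q+s)^r\cup\Sigma_0^{3r}.$$
Conversely, $\omega_0+P+s$ has as local models a translate of $V$ and $\omega_0+s$. Thus $V$ has an eigenvalue within $r$ of $E_0+s$.

It follows that the largest eigenvalue of $V$ below $E_0+c$ is within $r$ of $E_0+s$. It is continuous in $(\omega,t,s)$. It is strictly increasing in $s$, because an eigenfunction cannot vanish at two consecutive sites. So for $|e-E_0|\le r$ it equals $e$ for a unique value $s=s(\omega,t,e)$, and this value is continuous.

For $e=E_0$, the rest of the spectrum lies in $Q^{3r}\setminus[E_0,E_0+c]$. By uniform separation of eigenvalues, it lies in a fixed compact subset of $\mathcal A$. For $e$ in a sufficiently small interval $I$ about $E_0$, it lies in a slightly larger compact set $K\subset\mathcal A$ disjoint from $\bar I$.

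We have built a token on $I$. Cover $K$ by $O$ and a chain, and append $I$ to that chain. This gives $E_0\in\mathcal A$, a contradiction. ∎

### 3.3. Collisions

**Lemma 4.** *Let $\Phi$ be a token on $I$, and let $J\subset I$ be a compact interval on which $L'\ne0$. Let $\mathcal Q$ be a defect family in which each $V_p$ has an eigenvalue $e=e(p)\in J$ and no other spectrum in $J^c$, for some fixed radius $c>0$.*

*For every $r>0$ there is $\tau>0$ with the following property. Let $[a,b]\subset J$ with $b-a\le\tau$. For those $p$ with $a<e<b$, put*
$$R=R(e)=-\frac{\log\big((e-a)(b-e)\big)}{2L(e)} .$$
*Then there are potentials*
$$U_p=V_p+\Phi(\omega_p,t_p+R,e')+s_1\chi_{t_p}+s_2\chi_{t_p+R}-\gamma,$$
*with $e'\in(a,b)$ and $|s_1|+|s_2|+|\gamma|\le r/2$, such that:*

1. *$U_p$ and $\gamma$ depend continuously on $p$, and $a,b$ are eigenvalues of $U_p$;*
2. *for every compact interval $J'$,*
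$$\#(U_p,J')\le\#(V_p,J'^{\,r})+\#\big(\omega_p+\Phi(\omega_p,t_p+R,e'),J'^{\,r}\big);$$
3. *for fixed $a,b$, as $e\to a$ or $e\to b$, we have $e+e'\to a+b$ and $s_1,s_2,\gamma\to0$, uniformly in $p$.*

*Proof.* Write $t=t_p$. Let $\omega$ be any element of $\Omega$ agreeing with $V_p$ outside $[t-D,t+D]$. Such pairs $(p,\omega)$ form a compact set modulo translation, and all estimates below are uniform over it. Note that $R\to\infty$ as $\tau\to0$.

*The eigenvalue equation.* Fix a small $\kappa>0$, with $J^{3\kappa}\subset I$ and $L'\neq0$ on $J^{3\kappa}$. Let $E,x,y$ range over $[e-3\kappa,e+3\kappa]$.

By first-order perturbation theory, there is a unique small $s_1=s_1(p,x)$ for which $V_p+s_1\chi_t$ has eigenvalue $x$. Its $x$-derivative is bounded. Likewise, the token is differentiable in its energy, with bounded derivative. Put
$$A=V_p+s_1\chi_t-\omega,\qquad B=\Phi(\omega,t+R,y).$$

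Let $u^\pm$ be real solutions of $H_\omega u=Eu$ decaying at $\pm\infty$. Continuing $u^-$ from the left through $A$ gives $d_Au^-+c_Au^+$. Continuing $u^+$ from the right through $B$ gives $d_Bu^++c_Bu^-$. Thus $E$ is an eigenvalue of $\omega+A+B$ exactly when $d_Ad_B=c_Ac_B$.

The Wronskian ratio $d_A$ has a simple zero at $E=x$, and $c_A\neq0$ there. The same holds for $B$ at $E=y$. For small $\kappa$, the eigenvalue equation therefore reads
$$(E-x)(E-y)=h(E,x,y),\qquad h=\frac{c_A(E-x)}{d_A}\cdot\frac{c_B(E-y)}{d_B}\neq0. \tag{1}$$

Put $|u|_n=(u_n^2+u_{n+1}^2)^{1/2}$, $n=\lfloor t\rfloor$ and $m=\lfloor t+R\rfloor$. Normalize $u^\pm$ at $n$ in the first factor of $h$, and at $m$ in the second. By compactness,
$$\log|h|=\log\frac{|u^+|_m\,|u^-|_n}{|u^+|_n\,|u^-|_m}+(\text{a function bounded in }C^1(E,x,y)).$$
The first term is a Birkhoff sum of a function of $(\omega,E)$ with mean $-2L(E)$. This function and its $E$-derivative are jointly continuous. Unique ergodicity gives, uniformly as $R\to\infty$,
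$$\begin{gathered}\log|h|=-2RL(E)+o(R),\qquad \partial_E\log|h|=-2RL'(E)+o(R),\\ \partial_x\log|h|=O(1),\qquad\partial_y\log|h|=O(1).\end{gathered}\tag{2}$$

For $x=y=e$ and large $R$, Lemma 1 shows that $\omega+A+B$ has an eigenvalue within $\kappa$ of $e$. By (1), $h>0$ at that point, and hence everywhere.

*Solving the equation.* We seek $\gamma,e'$ with $|\gamma|\le\kappa$ and $|e'-e|\le\kappa$ such that, for $x=e+\gamma$ and $y=e'+\gamma$, both $a+\gamma$ and $b+\gamma$ are eigenvalues. Write $h_a=h(a+\gamma,e+\gamma,e'+\gamma)$, and define $h_b$ similarly. The conditions are
$$(e-a)(e'-a)=h_a,\qquad (b-e)(b-e')=h_b. \tag{3}$$
They force $a<e'<b$.

Put $z=\log\frac{e'-a}{b-e'}$ and $z_0=\log\frac{b-e}{e-a}$. The quotient of the two equations is
$$z=z_0+\log h_a-\log h_b .$$
Since $|de'/dz|\le\tau$, the right side is a contraction in $z\in\mathbb R$ for small $\tau$. By (2), its fixed point $z(\gamma)$ satisfies
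$$|z-z_0|\le CR\tau,\qquad dz/d\gamma=o(R)\quad\text{as }\tau\to0. \tag{4}$$

It remains to find a zero of $F(\gamma)=\log h_a-\log((e-a)(e'-a))$. The function $\log(e'-a)$ is $1$-Lipschitz in $z$ and equals $\log(b-e)$ at $z_0$. By (2), (4) and the definition of $R$, as $\tau\to0$,
$$\frac{F(\gamma)}{2R}=L(e)-L(e+\gamma)+o(1),\qquad \frac{F'(\gamma)}{2R}=-L'(e+\gamma)+o(1).$$
So $F$ has exactly one zero in $[-\kappa,\kappa]$, and this zero tends to $0$ with $\tau$.

Set $U_p=\omega+A+B-\gamma$. It has the stated form, with $s_1,s_2=O(\gamma)$, and has eigenvalues $a,b$. Statement 2 is Lemma 1, with $\mathbb Z$ split at $t+R/2$.

*Continuity.* For large $R$, $\Phi_0(\omega,t+R)$ does not depend on the choice of $\omega$. Let $\omega'$ be another choice. The function $s$ is uniformly continuous modulo translation and strictly increasing in the energy. Hence $B=\Phi(\omega',t+R,y')$ with $y'=y+o(1)$. The same $U_p$ and $\gamma$ therefore solve the problem for $\omega'$. By uniqueness, they do not depend on $\omega$.

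Limits of solutions of (3) are solutions. Compactness and uniqueness now give continuity in $p$.

*The endpoints.* Fix $a,b$ and let $e\to a$. Then $R\to\infty$ and $z_0=2RL(e)+O(1)$. For small $\tau$, (4) gives $z\to\infty$, that is, $e'\to b$. The first equation in (3), together with (2), then gives $L(a+\gamma)\to L(a)$. So $\gamma\to0$. The case $e\to b$ is symmetric. ∎

Two tokens can also collide. Fix $r_0>0$ such that $K_1=K^{r_0}$ misses $\bar I$. Let $J_*\subset I$ be a compact interval on which $L'\ne0$. Apply Lemma 4 to the family of all $\omega+\Phi(\omega,t,e)$ with $e\in J_*$, choosing $r$ so that
$$r\le r_0,\qquad r<\epsilon-\sup\|\Phi\|,\qquad J_*^{2r}\cap K=\emptyset.$$
By statements 1 and 2, the resulting potentials satisfy
$$\sigma(U)\subset K_1\cup\{a,b\}. \tag{5}$$
Call a compact subinterval of $J_*$ *short* if its length is at most the $\tau$ obtained in this way.

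### 3.4. Clearing a short interval

**Lemma 5.** *Let $J$ be short. Let $\mathcal P$ be balanced, with $\#(V_p,J^c)\le1$ for all $p$ and some radius $c>0$. For every $r>0$ there is a finite set $\Lambda\subset J$ such that, for every $\eta>0$, some dressing satisfies:*

* *(a) $\#(V'_p,J')\le\#(V_p,J'^{\,r})$ for all compact intervals $J'$ with $J'^{\,r}\cap(J\cup K_1)=\emptyset$;*
* *(b) $\sigma(V'_p)\cap J\subset\Lambda^\eta$.*

*Proof.* We may assume that $\eta<r<\min(c,r_0)$ and $J^r\cap K_1=\emptyset$. We may also assume that $\sup\|V_p-\omega_p\|$ and $\sup\|\Phi\|$ are both less than $\epsilon-r$.

Divide $J$ into $k$ equal cells, so small that Lemma 4 applies to each of them, with tolerance $r/2$, for the family $\{p:\#(V_p,J)=1\}$. Let $\Lambda$ be the set of cell endpoints. We use a small number $\delta$, and then a large number $\Delta$ depending on $\delta$. Fix a continuous $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $[-1/4,1/4]$ and supported in $[-1/3,1/3]$.

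*Exchanges.* Consider a defect at position $t$ whose eigenvalue $e$ lies in $[a,b]$. An *exchange* is the following rule, which depends on $e$.

1. As $e$ runs over $[a,a+\delta]$, add a token of energy $b$ whose position moves linearly from $t+\Delta$ to $t+R(a+\delta)$.
2. For $a+\delta<e<b-\delta$, use the collision of Lemma 4, with the constant $-\gamma$ replaced by $-\gamma\zeta((\cdot-t)/\Delta)$.
3. As $e$ runs over $[b-\delta,b-\delta/2]$, add a token of energy $a$ whose position moves linearly from $t+R(b-\delta)$ to $t+\Delta$. For larger $e$, leave it there.

Since $J$ is short, the rule also applies when the defect is itself a token, for any $a<b$ in $\Lambda$. Running $e$ from $a$ to $b$, or backwards, then swaps the energies of two tokens at distance $\Delta$.

*The dressing.* Let $\phi$ rise linearly from $0$ to $1$ on $J$. Since $\mathcal P$ is balanced, $\Theta_\phi$ has a continuous lift $\vartheta:\mathcal P\to(0,m/k)$ for some integer $m$. Number the cells $0,\dots,k-1$ from left to right, and let $[a_j,b_j]$ be cell number $j\bmod k$. When $j/k<\vartheta(p)<(j+1)/k$, the potential $V_p$ has an eigenvalue $e(p)\in(a_j,b_j)$, and it is an affine function of $\vartheta(p)$.

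When $\vartheta(p)=j/k$, add to $V_p$ tokens at positions $t_p+\Delta,\dots,t_p+m\Delta$, with energies
$$(b_j,b_{j+1},\dots,b_{m-1},a_0,\dots,a_{j-1}).$$
All tokens are formed using $\omega_p$.

For $j/k<\vartheta(p)<(j+1)/k$, apply the exchange rule on $[a_j,b_j]$ to $V_p$ and the first token. This changes the energy of that token to $a_j$. While $e(p)$ runs over $[b_j-\delta/2,b_j]$, move $a_j$ to the end of the list by successive swaps of adjacent tokens. No swap is needed between equal energies. We arrive at the list prescribed for $(j+1)/k$. This defines a potential $W_p$ for every $p$.

*Continuity.* The sequence $W_p-V_p$ is supported within a bounded distance of $t_p$. It has two sources of discontinuity.

The first is the junctions $e=a+\delta$ and $e=b-\delta$. By statement 3 of Lemma 4, the jumps there tend to $0$ with $\delta$.

The second is the reference $\omega_p$. It does not affect the collision with $V_p$, by statement 1 of Lemma 4. Moreover, $\omega_p$ equals the continuously varying $V_p$ outside $[t_p-D,t_p+D]$. Single tokens depend uniformly continuously on $\omega$, and their distance from $t_p$ tends to infinity as $\delta\to0$. For fixed $\delta$, collisions of two tokens also depend uniformly continuously on $\omega$, and they occur at positions at least $\Delta$ from $t_p$.

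So the oscillation of $W_p-V_p$ is arbitrarily small if $\delta$ is small and then $\Delta$ is large. Mollification gives a dressing $V'_p$ with $\|V'_p-W_p\|\le\eta/4$.

*The spectrum.* Take $\delta<\eta/4$ small and $\Delta$ large. Lemma 1 applies to $V'_p$, with tolerance $\eta/2$, and with these local models:

* exactly one of $U_p$ and $V_p$, the latter only when $\sigma(V_p)\cap J\subset\Lambda^\delta$;
* single tokens with energies in $J\cap\Lambda^\delta$;
* collisions of two tokens, which satisfy (5) with $a,b\in\Lambda$;
* perturbations of $\omega_p$ of norm at most $r_0$, whose spectra lie in $K_1$.

Lemma 4 gives $\sigma(U_p)\cap J=\{a_j,b_j\}$. Thus every model has its spectrum in $J$ confined to $\Lambda^\delta$. Since $\Lambda$ contains the endpoints of $J$, (b) follows.

Only the first model can have spectrum outside $J\cup K_1$. So (a) follows from statement 2 of Lemma 4. ∎

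### 3.5. Proof of Proposition 2

Suppose that $I$ is an interval of a chain, with side set $K$, and that $\sigma(\mathcal P)\subset O'\cup I$ for an open set $O'\supset K$. We claim that some dressing has spectrum in $O'\cup\mathcal E$, with $\mathcal E$ open and $\mathfrak h(\mathcal E)$ arbitrarily small.

Choose $r_0$ so that also $K_1\subset O'$. The set $\sigma(\mathcal P)\setminus O'$ is compact in $I$. The function $L'$ has at most one zero in $I$, and eigenvalues are uniformly separated. We can therefore find disjoint short intervals $J_1,\dots,J_n$, and an open set $\mathcal E_0$ containing their endpoints, such that $\mathfrak h(\mathcal E_0)$ is arbitrarily small and
$$\sigma(\mathcal P)\subset O'':=O'\cup\mathcal E_0\cup J_1\cup\dots\cup J_n,\qquad \#(V_p,J_i^c)\le1 .$$
Here the radius $c$ is so small that the $J_i^c$ are disjoint from each other and from $K_1$. The set $O''$ is open.

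Apply Lemma 5 to $J_1$, with small $r$. By (a), the new spectrum lies in $(\sigma(\mathcal P)\cup J_1\cup K_1)^r\subset O''$. Also by (a), the counting hypothesis persists for $J_2,\dots,J_n$, with $c$ halved. By (b), we may replace $J_1$ in $O''$ by an arbitrarily small open neighbourhood of a finite set. Repeating this for $J_2,\dots,J_n$ proves the claim.

By Lemma 3, $\sigma(\mathcal P)$ is covered by $O$ and a chain $I_1,\dots,I_m$. Apply the claim to $I_m$, then to $I_{m-1}$, and so on. At each step, $O'$ consists of $O$, the preceding intervals of the chain, and the small sets already produced. ∎

## 4. Lyapunov exponents and a totally disconnected model

In Sections 4 and 5, $G=\mathbb T^d\times\mathbb F$, where $d\ge1$ and $\mathbb F$ is finite cyclic. The map $f$ is a minimal translation of $G$.

### 4.1. Smoothing

Let $\mathcal C=C(\mathbb R\times(\mathbb R\setminus\{0\}))$, with a complete metric for locally uniform convergence. For bounded measurable $w$ on $G$, let $N_w$ be the integrated density of states. Put
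$$(S_\rho F)(E,\lambda)=\int_0^1F(E-\lambda\rho u,\lambda)\,du .$$
For $F\in\mathcal C$, we have $S_\rho F\to F$ as $\rho\to0$. By the Thouless formula,
$$S_\rho L_w(E,\lambda)=\int k_{\lambda\rho}(E-E')\,dN_{\lambda w}(E'),\qquad k_c(E)=\int_0^1\log|E-cu|\,du. \tag{6}$$
The kernel is jointly continuous for $c\ne0$. The moments of $dN_{\lambda w}$ are integrals of polynomials in $\lambda$ and finitely many translates of $w$. This yields two facts.

**(L1)** $S_\rho L_w\in\mathcal C$. If $w_i\to w$ boundedly in measure, then $S_\rho L_{w_i}\to S_\rho L_w$ in $\mathcal C$.

**(L2)** Suppose $w_i\to w$ uniformly, $0\le\rho_i\to0$, and $S_{\rho_i}L_{w_i}\to F$ in $\mathcal C$. Then $F=L_w$.

To prove (L2), fix $\lambda$. Weak convergence of the underlying measures gives $F=L_w$ for almost every $E$, so the two functions have the same Poisson integral. Evaluate it at $E+iy$ and let $y\downarrow0$. It tends to $F(E,\lambda)$ by continuity. It tends to $L_w(E,\lambda)$ by the Thouless formula and monotone convergence.

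**Lemma 6.** *For bounded measurable $w$ and $\rho>0$, there is $h\in C(G)$ with $\|h\|\le2\rho$ such that $L_{w+h}$ belongs to $\mathcal C$ and is arbitrarily close to $S_\rho L_w$.*

*Proof.* Let $x$ be the first circle coordinate, with frequency $\alpha$. Take $q_i\to\infty$ with $q_i\alpha\to0$ in $\mathbb T$, and put $\theta_i=2\operatorname{dist}(q_ix,\mathbb Z)$. Then $\theta_i\circ f-\theta_i\to0$ uniformly. By the Riemann–Lebesgue lemma, $\int g\theta_i^n\to\int g\cdot\int_0^1u^n\,du$ for bounded measurable $g$.

Thus the moments of $dN_{\lambda(w+\rho\theta_i)}$ converge to those of $\int_0^1dN_{\lambda(w+\rho u)}\,du$, locally uniformly in $\lambda$. By (6),
$$S_{\rho'}L_{w+\rho\theta_i}\to S_{\rho'}S_\rho L_w\qquad\text{for every }\rho'>0 .$$

Start with $w_0=w$ and $\rho_0=\rho$. Given $w_j$ and $\rho_j$, choose a small $\rho_{j+1}\le\rho_j/2$. Then put $w_{j+1}=w_j+\rho_j\theta_i$ with $i$ large. This makes $S_{\rho_{j+1}}L_{w_{j+1}}$ as close to $S_{\rho_j}L_{w_j}$ as we wish. Choose the errors with small sum and apply (L2). ∎

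### 4.2. Cutting the circles

To *cut* a circle along a countable dense set is to replace each point $x$ of that set by two points $x-<x+$, using the order topology. The result is a Cantor space.

Write $G=G_1\times\dots\times G_d$, with $G_i=\mathbb T$ for $i<d$ and $G_d=\mathbb T\times\mathbb F$. Let $\hat G_i$ be $G_i$ cut along the orbit of its identity element. Put
$$X_k=G_1\times\dots\times G_k\times\hat G_{k+1}\times\dots\times\hat G_d .$$
Thus $X_0$ is totally disconnected and $X_d=G$.

The translation lifts to each $X_k$. The projection to $G$ is one-to-one over a set of full measure, and each nonempty open set contains the preimage of a nonempty open set. So the lift is uniquely ergodic and minimal. The same holds for cuts along other countable dense invariant sets. We regard functions on these spaces as measurable functions on $G$.

**Lemma 7.** *Let $v\in C(G)$ and $\rho,\eta>0$, and let $\mathcal K\subset\mathbb R\times(\mathbb R\setminus\{0\})$ be compact. There is $w\in C(X_0)$ such that $\|w-v\|<2\rho$, $\mathfrak h(\Sigma(w))<\eta$, and $L_w\in\mathcal C$ is positive on $\mathcal K$ and arbitrarily close to $S_\rho L_v$.*

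*Proof.* By [ABD], choose $v_1\in C(G)$ very close to $v$, with nowhere dense spectrum. There is $\gamma>0$ such that every interval of length $\rho$ contains an interval of length $4\gamma$ missing $\Sigma(v_1)$.

Approximate $v_1$, with error much smaller than $\gamma$, by a non-periodic locally constant function $v_0$ on $X_0$. By (L1), we can make $F=S_\rho L_{v_0}$ as close to $S_\rho L_v$ as we wish. By Kotani's theorem, $F>0$ everywhere. For large $m$ and every $E$, there is $j\in\{0,\dots,m-1\}$ with
$$\operatorname{dist}\big(E,\Sigma(v_0+\rho j/m)\big)\ge\gamma. \tag{7}$$

Let $x,\alpha$ be as in Lemma 6. Take a large continued fraction denominator $Q$ of $\alpha$, and set $m=\lfloor Q^{1/4}\rfloor$. The points $q\alpha$ with $Q\le q<2Q$ are $2/Q$-dense in $\mathbb T$. So one such $q$ has fractional part $\{q\alpha\}\in[m^{-3},2m^{-3}]$.

Put $\theta=\lfloor m\{qx\}\rfloor/m$. On each circle, move its discontinuities by less than $m^{-10}$ into the cut set, so that $\theta\in C(X_0)$. Let $w_0=v_0+\rho\theta$. Along every orbit, each value $j/m$ of $\theta$ occurs on runs of length at least $m^2/3$, and these runs recur within $2m^3$ steps. The constants below do not depend on $m$.

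*The spectrum.* Let $E\in\Sigma(w_0)$. By Johnson's theorem, some potential of the family has a solution $u$ with $\|u\|_\infty=1$ and $|u_0|\ge1/2$. Choose $j$ as in (7), and take the nearest full run of the value $j/m$ on each side of $0$.

Restrict $u$ to one of these runs, and apply the Combes–Thomas estimate for $v_0+\rho j/m$. This gives $|u_n|\le Ce^{-cm^2}$ near the middle of the run. Cutting $u$ off at the two midpoints shows that $E$ is within $Ce^{-cm^2}$ of a Dirichlet eigenvalue of a word of $w_0$ of length $O(m^3)$.

The function $w_0$ is constant on the cells of a product partition with $O(m^5)$ arcs in each coordinate. So there are at most $m^C$ such words. Hence $\Sigma(w_0)$ is covered by $m^{C'}$ intervals of length $O(e^{-cm^2})$.

*The exponent.* Up to $O(1/m)$, the integrated density of states equals the mean normalized eigenvalue count on a box of length $m$. Outside a set of phases of measure $O(1/m)$, $\theta$ is constant on the box.

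Fix all coordinates except $x$. The word of $v_0$ on the box is then constant on each of $O(m)$ arcs. On these arcs, the values of $\theta$ are equidistributed up to a total error $O(m/q)$. Consequently, uniformly in $E$ and $\lambda$,
$$\begin{aligned}N_{\lambda w_0}(E)&=\frac1m\sum_{j<m}N_{\lambda v_0}(E-\lambda\rho j/m)+O(1/m)\\&=\int_0^1N_{\lambda v_0}(E-\lambda\rho u)\,du+O(1/m).\end{aligned}$$

Put $\rho'=e^{-\sqrt m}$. On bounded intervals, $k_{\lambda\rho'}$ has total variation $O(\sqrt m)$, locally uniformly in $\lambda\ne0$. Integrating by parts in (6) gives $S_{\rho'}L_{w_0}-S_{\rho'}F\to0$ as $m\to\infty$. Thus $S_{\rho'}L_{w_0}\to F$ in $\mathcal C$.

Apply Lemma 6 to $w_0$ and $\rho'$. The resulting $w$ has $L_w$ close to $F$. Its spectrum is covered by $m^{C'}$ intervals of length $O(e^{-\sqrt m})$. Taking $m$ large proves the lemma. ∎

## 5. Closing a cut

**Proposition 8.** *Let $1\le k\le d$, $v\in C(G)$ and $w\in C(X_{k-1})$. Suppose that $\|w-v\|<\epsilon_0$, $\mathfrak h(\Sigma(w))<\eta$ and $L_w\in\mathcal C$. Then there is $w'\in C(X_k)$ such that $\|w'-v\|<9\epsilon_0$, $\mathfrak h(\Sigma(w'))<\eta$, and $L_{w'}\in\mathcal C$ is arbitrarily close to $L_w$.*

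Write $X_k=Y\times\mathbb T$, where $\mathbb T$ is the $k$-th circle, and write the dynamics as $(y,x)\mapsto(gy,x+\alpha)$. Let $\mathbb S$ be $\mathbb T$ cut along $\mathbb Q+\alpha\mathbb Z$. Then $C(X_{k-1})\subset C(Y\times\mathbb S)$. For a function $w$ on $Y\times\mathbb S$, write
$$V_{y,x}(n)=w(g^ny,x+n\alpha).$$
Fix a finite union $O$ of bounded open intervals with $O\supset\Sigma(w)$ and $\mathfrak h(O)<\eta$.

### 5.1. Removing the net spectral flow

Suppose $V,V'$ differ only on $[-D,D]$, and $E$ lies outside both spectra. Define the *charge*
$$\xi_E(V,V')=\operatorname{tr}\big(1_{(E,\infty)}(H_{V'})-1_{(E,\infty)}(H_V)\big).$$
For $0<|x|\le1$, we have $\operatorname{sign}x=x\sum_j\binom{2j}{j}4^{-j}(1-x^2)^j$. After rescaling, this writes $1_{(E,\infty)}=\sum_j\pi_j$ on the two spectra. Here $\pi_j$ is a polynomial of degree at most $2j+1$, exponentially small in $j$ on those spectra.

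The operator $\pi_j(H_{V'})-\pi_j(H_V)$ is supported in a box of size $O(D+j)$. So the corresponding series converges in trace norm, and $\xi_E$ is an integer.

The convergence is uniform given $D$, a bound on the potentials, and a lower bound on the distance from $E$ to the spectra. Under such bounds, *two pairs which are sufficiently close on a sufficiently long window have the same charge.*

When both spectra lie in $O$, let $\xi(V,V')$ be the vector of charges, with one entry for each component of $\mathbb R\setminus O$.

Call $w\in C(Y\times\mathbb S)$ *neutral* if $\Sigma(w)\subset O$ and there are finitely many rationals $x_l$ and a number $D$ such that:

* $w(y,x-)=w(y,x+)$ unless $x=x_l+n\alpha$ for some $l$ and $|n|\le D$;
* $\xi(V_{y,x_l-},V_{y,x_l+})=0$ for all $y$ and $l$.

**Lemma 9.** *The function $w$ in Proposition 8 is a limit in measure of neutral functions $w_i$, with $\sup_i\|w_i-v\|<3\epsilon_0$ and with spectra in a fixed compact subset of $O$.*

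*Proof.* By uniform approximation in $C(X_{k-1})$, we may assume that $w$ is a step function of $x$, with jumps only at $n\alpha$, $|n|\le D$. Put
$$P_y=V_{y,0+}-V_{y,0-},\qquad \xi(y)=\xi(V_{y,0-},V_{y,0+}).$$
Then $\|P_y\|\le2\|w-v\|$, and $\xi$ is locally constant.

*The charge is a coboundary.* The matrix entry $\pi_j(H_{V_{y,x}})(0,0)$ is a step function of $x$. Let $a_{j,n}(y)$ be its jump at $n\alpha$. These jumps are continuous in $y$, exponentially small in $j$, and zero unless $|n|=O(D+j)$. Their sum over $n$ is zero, because $x$ ranges over a circle. Each entry of $\xi$ therefore has the form
$$\sum_{j,n}a_{j,n}\circ g^n=\sum_{j,n}(a_{j,n}\circ g^n-a_{j,n}).$$
Telescoping each term gives $\xi=\psi\circ g-\psi$ with $\psi$ continuous. Modulo integer vectors, $\psi$ is invariant, hence constant. So $\psi$ is locally constant.

*The case $k=d$.* Here $Y=\mathbb T^{d-1}\times\mathbb F$. Since $G_d$ was cut only along the orbit of its identity, $P_y=0$ outside the identity component of $Y$. On that component $\xi$ is constant. Being a coboundary, $\xi$ has mean zero. So $\xi=0$, and $w$ is neutral.

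*The case $k<d$.* We move the jumps slightly, so that they occur in groups of total charge zero.

Fix a value $\psi_0$ of $\psi$, and let $\kappa(y)=\min\{j\ge0:\psi(g^{-j}y)=\psi_0\}$. This function is bounded and locally constant. Since $Y$ has the infinite totally disconnected factor $\hat G_d$, there are nonempty clopen sets $Z\subset\{\psi=\psi_0\}$ with arbitrarily long minimal return time.

For $y\in Z$ with first return time $h$, and $0\le n<h$, put
$$c_n=-n\alpha,\qquad c'_n=-n\alpha+\kappa(g^ny)\alpha .$$
The indices with a common value of $c'_n$ form an interval from one visit to $\{\psi=\psi_0\}$ up to, but excluding, the next. So their charges $\xi(g^ny)$ sum to zero.

Fix a small $\delta>0$. The system $Y\times\mathbb T$ is uniquely ergodic, with product measure. Hence, for each value $a$ of $\xi$, the lists $(c_n)$ and $(c'_n)$, restricted to $\xi(g^ny)=a$, both become equidistributed in $\mathbb T$ as $h\to\infty$. This holds uniformly in $y$.

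Match each such pair of lists in increasing order. If return times are long enough, this gives a permutation $\pi$ of $\{0,\dots,h-1\}$ which preserves $\xi(g^ny)$ and satisfies $\operatorname{dist}(c_n,c'_{\pi(n)})<\delta/2$. Let $x_n$ be a rational within $\delta/2$ of $c'_{\pi(n)}$, using equal rationals for equal points. Then
$$\sum_{n:\,x_n=x}\xi(g^ny)=0\qquad\text{for every }x. \tag{8}$$

Make these choices depend only on the word $(\psi(g^ny))_{0\le n\le h}$. Then $b(g^ny)=x_n+n\alpha \pmod 1$ defines a locally constant function $b:Y\to(-\delta,\delta)$. Put
$$\tilde V_{y,x}=V_{y,x}+\sum_n\big(1_{[b(g^ny),\delta)}-1_{[0,\delta)}\big)(x+n\alpha)\;P_{g^ny}(\cdot-n).$$
This family is generated by a function $\tilde w\in C(Y\times\mathbb S)$, which equals $w$ outside a set of measure $O(\delta)$. The jump $P_{g^ny}(\cdot-n)$ now occurs at $x+n\alpha=b(g^ny)$ instead of at $x+n\alpha=0$.

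As $\delta\to0$, the sites $n$ with $x+n\alpha\in[-\delta,\delta]$ become arbitrarily far apart. On a long window about each of them, $\tilde V_{y,x}$ agrees with a translate of $V_{g^ny,0-}$ or of $V_{g^ny,0+}$. Hence $\|\tilde w-v\|\le3\|w-v\|$. By Lemma 1, the spectrum lies in an arbitrarily small neighbourhood of $\Sigma(w)$, whichever signs are chosen at these sites.

We can therefore perform simultaneous jumps one at a time. Charges add, and by their locality the jump at site $n$ has charge $\xi(g^ny)$.

The jumps of $\tilde w$ occur at finitely many points of $\mathbb Q+\alpha\mathbb Z$. At a rational $x$, the sequence $\tilde V_{y,x}$ jumps only if $y\in Z$. In that case its jump consists of the terms with $0\le n<h$ and $x_n=x$. By (8), $\tilde w$ is neutral. ∎

### 5.2. Interpolating across neutral jumps

**Lemma 10.** *Let $w$ be neutral, with $\|w-v\|<\epsilon_1$, and let $\eta_1>0$. There are $w_i\in C(Y\times\mathbb T)$ converging to $w$ in measure, with $\sup_i\|w_i-v\|<3\epsilon_1$. Their spectra lie in a fixed compact subset of $O\cup\mathcal E$, where $\mathcal E$ is open and $\mathfrak h(\mathcal E)<\eta_1$.*

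*Proof.* Let $\Omega=\{V_{y,x}:(y,x)\in Y\times\mathbb S\}$. If $\Omega$ is finite, the jumps $V_{y,x_l+}-V_{y,x_l-}$ are both periodic and finitely supported. They then vanish, and we take $w_i=w$. Otherwise we use Section 3, with $\epsilon=2\epsilon_1$.

*A balanced family.* Let $\mathcal P_0=(\Omega\times\mathbb R)/\mathbb Z$, with $V_p=\omega_p=\omega$ and $t_p=t$ at $p=(\omega,t)$. For each $l$, attach a cylinder $Y\times[0,1]$ by identifying $(y,0)$ with $(V_{y,x_l-},0)$ and $(y,1)$ with $(V_{y,x_l+},0)$. For $0<u<1$, put
$$V_p=(1-u)V_{y,x_l-}+uV_{y,x_l+},\qquad \omega_p=V_{y,x_l+},\qquad t_p=0.$$
This defines a defect family $\mathcal P$.

Take a gap not contained in $O$, and a smooth $\phi$ for it. On $\mathcal P_0$ we have $\Theta_\phi=0$. Along a segment $\{y\}\times[0,1]$, with operators $H_u$, the function $\operatorname{tr}(\phi(H_u)-\phi(H_0))$ is continuous, by Duhamel's formula. It lifts $\Theta_\phi$, because a trace class difference of projections has integer trace. It vanishes at $u=0$, and by neutrality also at $u=1$.

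By homotopy lifting, $\Theta_\phi$ has a continuous real lift on $\mathcal P$. So $\mathcal P$ is balanced. Fix a dressing $V'_p$ given by Proposition 2, with support radius $D'\ge D$.

*Placing the dressed defects.* Choose a common multiple $q$ of the denominators of the $x_l$ such that $\beta=\{q\alpha\}$ is small. Then choose a rational $\delta>0$ much smaller than $\beta/q$.

The *markers* of $z=(y,x)$ are the real numbers $t$ with $qx+t\beta\in\mathbb Z$. They are $1/\beta$ apart, and they shift by $-1$ under the dynamics. For $x\notin\mathbb Q+\alpha\mathbb Z$, assign a point $p(z,t)\in\mathcal P$ to each marker as follows.

* If $x+n\alpha=x_l+u\delta$ with $0<u<1$, then $n-qu\delta/\beta$ is a marker. Assign to it the point $(g^ny,u)$ of the $l$-th cylinder, translated to position $n$.
* To every other marker $t$, assign $(V_z,t)\in\mathcal P_0$.

Define
$$W_z=V_z+\sum_t\big(V'_{p(z,t)}-\omega_{p(z,t)}\big).$$
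By equivariance, $W_z$ is generated by the function $\bar w(z)=W_z(0)$. For small $\beta$, the terms have disjoint supports. So $\|\bar w-w\|<2\epsilon_1$, and $\bar w=w$ outside a set of measure $O(D'\beta)$.

Now let $\beta\to0$, with $\delta$ sufficiently small in terms of $q$ and $\beta$. On any window of fixed size about a marker, $W_z-V'_{p(z,t)}$ tends uniformly to zero. Away from the markers, $W_z=V_z$. By Lemma 1, $\sigma(W_z)$ lies in an arbitrarily small neighbourhood of the compact set $\bigcup_p\sigma(V'_p)\subset O\cup\mathcal E$.

*The oscillation of $\bar w$ tends uniformly to zero.* A jump of $w$ at $z$ forces a marker in $[-D,D]$. So if $z$ has no marker in $[-D'-1,D'+1]$, then $\bar w=w$ near $z$ and the oscillation at $z$ is zero.

Otherwise, follow that marker as $z$ varies. Since $V'_p$ is uniformly continuous in $p$, it suffices to check that the assigned point and its position have small oscillation. There are three kinds of possible discontinuity.

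* At $x+n\alpha=x_l$, where the marker enters a cylinder, the two limits agree by the attaching map.
* At $x+n\alpha=x_l+\delta$, where it leaves, the limits are translates of $(V_{g^ny,x_l+},0)$ and $(V_{g^ny,x_l+\delta},-q\delta/\beta)$. These are close.
* While the assigned point is $(V_z,t)$, the sequence $V_z$ may jump near another marker. That marker is at distance at least $1/\beta$, so this jump is small in the product topology.

Mollifying $\bar w$ gives the required continuous functions. Their spectra can be computed along any orbit with $x\notin\mathbb Q+\alpha\mathbb Z$, so the spectral inclusion persists. ∎

### 5.3. Proof of Proposition 8

Take the sequence $w_i$ from Lemma 9. Choose $\rho$ so small that $S_\rho L_w$ is close to $L_w$. Require also that perturbations of the $w_i$ of norm at most $2\rho$ keep their spectra in $O$ and their distance to $v$ below $3\epsilon_0$.

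By (L1), $S_\rho L_{w_i}$ is close to $L_w$ for large $i$. Lemma 6 then gives $\tilde w=w_i+h$ with $L_{\tilde w}\in\mathcal C$ close to $L_w$. The function $\tilde w$ is still neutral. Indeed, $h$ has no jumps, and the charges are constant along $w_i+uh$, $0\le u\le1$.

Apply Lemma 10 to $\tilde w$, with $\epsilon_1=3\epsilon_0$ and $\eta_1=\eta-\mathfrak h(O)$. Apply (L1) and Lemma 6 to the resulting sequence in the same way, with a new small $\rho$. We obtain $w'\in C(X_k)$ with $\|w'-v\|<9\epsilon_0$ and $\Sigma(w')\subset O\cup\mathcal E$, and with $L_{w'}\in\mathcal C$ close to $L_w$. ∎

## 6. Proof of the Theorem and the Corollary

If $X$ is totally disconnected, the Theorem follows from [A] and [DG].

Otherwise, $X$ has a character of infinite order. By minimality, $X$ is abelian and its dual group embeds in the circle. Hence each trigonometric polynomial on $X$ factors through a quotient $G=\mathbb T^d\times\mathbb F$, with $d\ge1$ and $\mathbb F$ finite cyclic. Trigonometric polynomials are dense, so it suffices to treat $G$.

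Let
$$\mathcal G=\{(v,L_v):v\in C(G),\ L_v\in\mathcal C\}\subset C(G)\times\mathcal C .$$
By (L2), $\mathcal G$ is closed, hence complete. By Lemma 6, its projection to $C(G)$ is dense.

Fix $\nu$, $\eta$ and a compact set $\mathcal K\subset\mathbb R\times(\mathbb R\setminus\{0\})$. The conditions
$$\mathfrak h_\nu(\Sigma(v))<\eta,\qquad L_v>0\text{ on }\mathcal K \tag{9}$$
define an open subset of $\mathcal G$.

This subset is dense. Given $(v,L_v)\in\mathcal G$, apply Lemma 7 with a small $\rho$, and then Proposition 8 for $k=1,\dots,d$. We obtain $w\in C(G)$ satisfying (9), with $\|w-v\|<2\cdot9^d\rho$ and with $L_w\in\mathcal C$ arbitrarily close to $S_\rho L_v$. Finally, $S_\rho L_v\to L_v$ as $\rho\to0$.

Multiplication of $v$ by $\lambda\ne0$ induces a homeomorphism of $\mathcal G$. By Baire's theorem, a dense set of elements of $\mathcal G$ satisfies $L_v>0$ everywhere and
$$\mathfrak h_{1/n}(\Sigma(\lambda v))<1/n\qquad\text{for all }n\ge1 \tag{10}$$
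for every $\lambda\in\Gamma\cup(\mathbb Q\setminus\{0\})$.

Condition (10) is equivalent to $\dim_H\Sigma(\lambda v)=0$. It is a $G_\delta$ condition in $(v,\lambda)$, because the spectrum is compact and depends continuously on the potential. Fixing $v$ gives the Theorem. Fixing $\lambda=1$ gives the Corollary. ∎
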